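\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pr}{\mathbb P}
\newcommand{\m}{\mathbf m}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Err}{\mathcal E}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Local convergence of large random planar maps\\ with weights on both faces and vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small We show that large random planar maps which carry Boltzmann weights on the degrees of their faces and of their vertices converge locally to an infinite map, which is one-ended and recurrent. The frequency of every local pattern is exponentially concentrated. No smallness assumption is made: the result applies for instance to triangulations with an arbitrary bounded potential on vertex degrees. The proof replaces bijections with trees by three random walks, obtained from factorisations of permutations, and by an identity on branched covers of the sphere.}\end{quote}

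\section{Introduction}

The local limit of a large random planar map describes what is seen around a typical edge. Its existence was proved by Angel and Schramm \cite{AS} for uniform triangulations and by Krikun \cite{Kr} for quadrangulations. Stephenson \cite{St} extended this to critical Boltzmann maps, in which each face of degree $j$ has a weight $q_j$, and showed that the limit is recurrent. The bipartite case had been treated in \cite{BS}. The limit was then described through peeling \cite{Bu}, the convergence was shown to be quenched \cite{Stu}, and bipartite maps with prescribed face degrees were treated in \cite{BL}. Local limits are also known for some other exactly solvable models, see for example \cite{AMS,To}.

In the Boltzmann model the degrees of the vertices play no role in the weight, and both of the usual methods depend on this. The bijections with labelled trees turn face degrees into offspring numbers, but vertex degrees into non-local functions of the labels. Peeling rests on the fact that the unexplored region only depends on the length of its boundary, and this fails when the boundary vertices remember their degrees.

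Our subject is the model in which a vertex of degree $j$ has a weight $v_j$ as well. These \emph{dually weighted} maps have long been studied in physics, since the degree of a vertex of a triangulation is its curvature. The weights $v_j=j^\alpha$ appear in \cite{BKKM}. The general model was expanded in characters by Di Francesco and Itzykson \cite{DFI}, and Kazakov, Staudacher and Wynter \cite{KSW1,KSW2} analysed it by a non-rigorous saddle point method. They found, for a family of quadrangulations, that penalising curvature causes no phase transition, however strong the penalty is. We know of no local limit theorem in the literature for general dually weighted maps.

We prove one in Theorem \ref{main}. We ask that one of the two weight sequences be \emph{flexible}, a condition satisfied by every sequence bounded away from $0$ and $\infty$. The other may be flexible or have finite support. Under this assumption, the proportion of edges around which the map has a given shape is exponentially concentrated around a constant. In particular, there is no coexistence of phases at any value of the weights. Our proof does not cover the case where both sequences have finite support, and when $v\equiv1$ the theorem of \cite{St} allows more general face weights than ours.

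\medskip

We do not compute the limit. We encode maps by permutations and multiply these by transpositions through the root, that is by powers of a Jucys--Murphy element, a device which we take from Biane \cite{Bi}. Each transposition can be absorbed into an edge, a face or a vertex, and each choice gives a random walk. The Wiener--Hopf factorisation of these walks leads to a quadratic equation which plays the role of Tutte's. It is obtained by local operations only, so it remains approximately true when a pattern is given a small extra weight.

Solving the perturbed equation requires precise information on the critical point. We obtain it from an exact identity, found by moving one branch point of a cover of the sphere. This is the method by which relations between divisors are turned into recursions for Hurwitz numbers in \cite{Va,Zv}. The algebra which we apply to the identity is modelled on Givental's description of genus zero theories \cite{Gi}, and the equality of moments in \eqref{spitzer} is a combinatorial counterpart of the character formulas of \cite{KSW1}.

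\medskip

Section 2 contains the definitions, and Section 3 the main theorem with two applications. The exact identities are proved in Section 4 and used in Section 5 to study the critical point. Section 6 proves the convergence, and Section 7 shows that the limit is one-ended and recurrent.

\section{Background on dually weighted maps}

\subsection{Basic definitions}

\noindent\textbf{Weights.} Maps are planar, and may have loops and multiple edges. Let $q=(q_j)_{j\ge1}$ and $v=(v_j)_{j\ge1}$ be nonnegative sequences. We let $M_n$ be a rooted map with $n$ edges, chosen with probability proportional to
\[\prod_{f\text{ face}}q_{\deg f}\prod_{o\text{ vertex}}v_{\deg o}.\]
We always restrict $n$ to the values for which some map has positive weight.

We call $v$ \emph{flexible} if all its terms are positive and, for some $C$ and all $a,b\ge1$,
\begin{equation}\label{flex}
v_{a+b}\le Cv_av_b,\qquad v_a\le Cv_{a+1}.
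\end{equation}
Then $|\log v_j|=O(j)$ and, by Fekete's lemma, $\sum v_jx^j$ diverges at its radius of convergence. Our assumption is the following.
\begin{itemize}
\item[(A)] One of $q,v$ is flexible. The other is either flexible, or has finite support and a positive term of index at least $3$.
\end{itemize}
By duality, we assume in the proofs that $v$ is flexible.

\medskip
\noindent\textbf{Local convergence.} If $e$ is an oriented edge of a map $M$, we let $B_r(M,e)$ be the rooted map formed by the edges having an endpoint at distance less than $r$ from the origin of $e$. We omit $e$ when it is the root. Local convergence means convergence in distribution of all these balls.

\medskip
\noindent\textbf{Dessins.} A \emph{dessin} $\m$ is a triple $(\sigma_1,\sigma_2,\sigma_3)$ of permutations of a set of $|\m|$ \emph{sheets} which act transitively, satisfy $\sigma_1\sigma_2\sigma_3=1$ and have $|\m|+2$ cycles in total. Dessins are taken up to isomorphism, and products are read from left to right. The cycles of $\sigma_i$ are the \emph{points of type $i$}, and their lengths are their degrees. Let
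\[F=\sum_{\m}\frac{g^{|\m|}}{|\mathrm{Aut}\,\m|}\prod_{i=1}^3\ \prod_{o\text{ of type }i}t^i_{\deg o}.\]
This series is symmetric in the three types. We identify maps with dessins in one of two ways.
\begin{itemize}
\item If $q_j>0$ for some odd $j$, sheets are half-edges, and the points of types $1,2,3$ are the edges, faces and vertices. Then $t^1_j=\mathbf 1_{j=2}$, $t^2=q$ and $t^3=v$.
\item Otherwise the maps are bipartite. Sheets are edges, and the points of types $1,2,3$ are the black vertices, faces and white vertices. Then $t^1=t^3=v$ and $t^2_j=q_{2j}$.
\end{itemize}
Each type is thus either \emph{flexible} or \emph{finite} (its weights have finite support). Type $3$ is flexible. There is always a finite type, and we fix one, called $i_0$.

\medskip
\noindent\textbf{Notation.} We write $D=g\partial_g$, $\partial^i_j=\partial/\partial t^i_j$ and $F^i_j=\partial^i_jF$. Derivatives are taken before the weights are specialised. Thus $F^i_j$ counts dessins with a \emph{marked} point of type $i$ and degree $j$, which carries no weight and whose degree need not be in the support of $t^i$. The series $DF=\sum Z_ng^n$ counts rooted maps, and $g_c$ is its radius of convergence. If $A$ is a generating function, $A[f]$ is the same sum with each object counted $f$ times. The symbols $\lesssim$ and $\asymp$ denote inequalities up to constants, and $g$ always stays bounded away from $0$.

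\subsection{Local modifications}

A face of degree $j$ (even in the bipartite case) can be \emph{filled} with faces of allowed degrees by adding $O(j)$ edges: first add pendant edges, then cut off allowed faces by chords. By \eqref{flex}, this divides the weight of the rest of the map by at most $C^j$.

\begin{lemma}\label{fekete}
We have $0<g_c<\infty$, and $Z_n=g_c^{-n}e^{o(n)}$ along the integers $n$ such that $Z_n>0$.
\end{lemma}
\begin{proof}
Take two rooted maps, open their root edges into digons, join the digons by an edge and fill the resulting face. This gives $Z_{n+n'+c}\gtrsim Z_nZ_{n'}$ for a fixed $c$. Since $Z_n\le C^n$, Fekete's lemma applies.
\end{proof}

\begin{lemma}\label{surgery}
\emph{(i)} Let $i$ be a finite type. A dessin with a marked point of type $i$ and degree $a$ can be modified so that this mark is replaced by a marked sheet. The operation is at most $C^a$-to-one and divides the weight by at most $C^a$. It changes the size, and the number of vertices of each degree, by at most $Ca$. It preserves any other marked face or marked point of finite type.

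\emph{(ii)} With the same properties for $a=1$, a marked sheet can be replaced by a marked point of type $3$ and degree $1$.
\end{lemma}
\begin{proof}
A marked face is simply filled. In the remaining case of (i), the marked point is an ``edge'' made of $a$ half-edges. Cut the sphere along them. This gives at most $a$ discs, which are ordinary maps with simple boundaries of total length $a$, and there are at most $C^a$ ways to glue them back. Faces are preserved and vertices are split at most $a$ times, which costs at most $C^a$ by \eqref{flex}. Join the discs by edges and fill the outer face. For (ii), open the marked edge into a digon, add a pendant edge, and fill the face without touching the new vertex.
\end{proof}

In particular $F^{i_0}_a\le C^aDF$ and, with constants depending on $a,b$ but not on $j$,
\begin{equation}\label{dom}
DF^i_a\lesssim D^2F,\qquad \partial^i_a\partial^{i'}_bF\lesssim D^2F,\qquad D^2F\lesssim DF^3_1,\qquad \partial^i_aF^2_j\lesssim DF^2_j.
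\end{equation}

\section{Convergence to infinite dually weighted maps}

\begin{theo}\label{main}
Assume \emph{(A)}. There is a random infinite rooted map $M_\infty$ such that $M_n$ converges locally in distribution to $M_\infty$. Moreover, for every $r\ge1$, every rooted map $b$ and every $\eps>0$, there is $c>0$ such that, for large $n$,
\[\pr\Big(\Big|\frac{\#\{e: B_r(M_n,e)=b\}}{2n}-\pr\big(B_r(M_\infty)=b\big)\Big|>\eps\Big)\le e^{-cn}.\]
The degrees of the root vertex and of the root face of $M_\infty$ have exponential tails.
\end{theo}

\subsection{Two applications}

\noindent\textbf{$p$-angulations with a curvature potential.} Let $p\ge3$, let $\alpha\ge0$ and let $h$ be any bounded function. The sequence $v_j=j^\alpha e^{-h(j)}$ is flexible, so $p$-angulations with these vertex weights converge locally. One may for instance give weight $1$ to the vertices of degree $6$ of a triangulation and an arbitrarily small positive weight to all the others.

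\medskip
\noindent\textbf{Uniform maps with two given degree distributions.} The \emph{profile} of a map is the pair formed by the laws of the degrees of the vertex and of the face at a uniform corner. Let $\pi$ be the corresponding pair of laws at the root of $M_\infty$.

\begin{cor}
Let $\eps_n\to0$ slowly enough. Consider the rooted maps with $n$ edges and positive weight whose profile is within $\eps_n$ of $\pi$ in total variation. A uniform element of this set converges locally to $M_\infty$.
\end{cor}
\begin{proof}
The map $M_n$ lies in this set with probability tending to $1$, and the weights of two of its elements differ by a factor $e^{O(\eps_nn)}$. The exponential bound of Theorem \ref{main} therefore holds for the uniform distribution as well.
\end{proof}

\section{Exact identities}

In this section the $t^i_j$ are indeterminates and all series are formal in $g$. Note that $F^i_j=O(g^j)$. We set $W^i_j=jF^i_j$ and
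\begin{gather*}
V_i(x)=\sum_jt^i_jx^j,\qquad W_i(x)=\sum_jW^i_jx^{-j},\qquad H_i=V_i+W_i,\\
F_i(x)=\sum_jF^i_jx^{-j},\qquad \Phi_i(x)=F_i(x)-\sum_jt^i_j\frac{x^j}j.
\end{gather*}
We write $\theta=x\partial_x$, so that $\theta\Phi_i=-H_i$, and $\la f\ra$ for the constant term of a Laurent series $f(x)$.

\subsection{Transpositions through the root}\label{sec:JM}

A \emph{$k$-configuration} consists of a set of sheets with a root $p$, of transpositions $\tau_m=(p\ a_m)$ for $1\le m\le k$, and of permutations $\sigma_1,\sigma_2,\sigma_3$ such that $\tau_1\cdots\tau_k\sigma_1\sigma_2\sigma_3=1$. We ask that these act transitively and have genus $0$, meaning that the $\sigma_i$ have $n+2+k$ cycles in total, where $n$ is the number of sheets. By the Riemann--Hurwitz formula, no transitive tuple has more cycles than this.

The weight of a configuration is $g^{n-1}$ times the product of the weights of the cycles which avoid $p$. For $\ell=(\ell_1,\ell_2,\ell_3)$, let $P_k(\ell)$ be the total weight of the $k$-configurations in which the cycle of $\sigma_i$ through $p$ has length $\ell_i$ for each $i$. Set
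\[P(\ell)=\sum_{k\ge0}\eta^{-k-1}P_k(\ell),\qquad G=P(1,1,1),\qquad S=g\sum_\ell t^1_{\ell_1}t^2_{\ell_2}t^3_{\ell_3}P(\ell).\]
Let $T_i$ act on the variable $\ell_i$ by
\[(T_if)(l)=\sum_{j\ge1}t^i_jf(l+j)+\sum_{1\le j<l}W^i_jf(l-j).\]
It is the transition operator of a walk with step weights $H_i$, killed when it leaves $\{1,2,\dots\}$.

\begin{prop}\label{JM}
For $i=1,2,3$, we have
\begin{equation}\label{lin}
(\eta-T_i)P=P_0\qquad\text{on the set }\{\ell:\ \ell_{i'}=1\text{ for all }i'<i\}.
\end{equation}
Moreover,
\begin{equation}\label{dyson}
\eta G=1+GS.
\end{equation}
\end{prop}
\begin{proof}
Take $i=1$ and $k\ge1$. Delete $\tau_k$ and replace $\sigma_1$ by $\tau_k\sigma_1$. If $a_k$ lies in a cycle of $\sigma_1$ of length $j$ which avoids $p$, this cycle merges with that of $p$, and we get a $(k-1)$-configuration. Otherwise a cycle of some length $j<\ell_1$, containing $a_k$, is split off. There are then two cycles too many for transitivity, and there are at most two orbits. So the sheets fall into a $(k-1)$-configuration rooted at $p$ and a dessin rooted at $a_k$, the latter being counted by $W^1_j$. Both operations are reversible, hence $P_k=T_1P_{k-1}$.

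If $\sigma_1$ fixes $p$, then $\tau_k\sigma_1=\sigma_1\tau'$ where $\tau'$ is again a transposition through $p$, and we can absorb $\tau'$ into $\sigma_2$ in the same way. The case $i=3$ is similar.

For \eqref{dyson}, suppose that all the $\sigma_i$ fix $p$ and that $k\ge1$. Then $\tau_1\cdots\tau_k$ fixes $p$, so there is a first $m>1$ with $a_m=a_1$. We have $\tau_1\cdots\tau_m=(a_1\,a_2)\cdots(a_1\,a_{m-1})$. This substitution removes two transpositions, so the sheets fall as before into two orbits. One is an $(m-2)$-configuration rooted at $a_1$, all of whose cycles are weighted. The other is a $(k-m)$-configuration rooted at $p$. This is again reversible.
\end{proof}

The restriction of $P_0$ to each of the three axes through $(1,1,1)$ is the indicator function of this point. Hence $G=\sum_k\eta^{-k-1}T_i^k(1,1)$ for every $i$, and Spitzer's identity \cite[Chapter XVIII]{Fe} gives
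\begin{equation}\label{spitzer}
G=\frac1\eta\exp\sum_{k\ge1}\frac{\la H_i^k\ra}{k\eta^k}.
\end{equation}
In particular $\la H_i^k\ra$ does not depend on $i$.

\subsection{Moving a branch point}

A \emph{direction} is a family $\alpha=(\alpha^i_j)$, and $e^i_j$ denotes a basis direction. We set $\partial_\alpha=\sum\alpha^i_j\partial^i_j$ and
\[U^\alpha_i=\partial_\alpha\Phi_i=\sum_j\partial_\alpha F^i_j\,x^{-j}-\sum_j\alpha^i_j\frac{x^j}{j}.\]

\begin{prop}\label{master}
For all directions $\alpha$ and $\beta$, we have $\sum_i\la U^\alpha_iU^\beta_i\,\theta H_i\ra=0$.
\end{prop}
\begin{proof}
Fix distinct $b_1,b_2,b_3\in\mathbb C$. Consider rational functions $f$, up to reparametrisation of the source, which have given ramification over the $b_i$ and exactly one other critical point, this point being simple. Call $\omega$ its image, and label the points of the three fibres $f^{-1}(b_i)$. These functions form a finite unramified covering of the $\omega$-sphere minus the $b_i$. For fixed $\omega$, they are encoded by three permutations $\sigma_i$ and one transposition $\tau$.

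Let $o,o'$ be two of the labelled points, with degrees $l,l'$. In a coordinate $z$ which sends them to $0$ and $\infty$, write $f-f(o)\sim cz^l$ at $o$ and $f-f(o')\sim c'z^{-l'}$ at $o'$. The number $\Lambda=|c|^{1/l}|c'|^{1/l'}$ does not depend on $z$, and $\log\Lambda$ is harmonic on the covering.

Let $\delta=|\omega-b_i|$ tend to $0$. The degeneration is that of admissible covers \cite{HM}. For fixed small $r$, the preimage of $\{2\delta<|w-b_i|<r\}$ is a union of annuli, and one of degree $m$ has modulus $\frac1{2\pi m}\log\frac1\delta+O(1)$. The complementary pieces do not degenerate, once $f-b_i$ has been divided by $\delta$ on the inner ones. Hence $\log\Lambda=d_i\log\frac1\delta+O(1)$, where
\[d_i=\sum_{\text{annuli separating }o\text{ from }o'}\frac1m\ -\frac{\mathbf 1_{f(o)=b_i}}{l}-\frac{\mathbf 1_{f(o')=b_i}}{l'}.\]
The sum of $\log\Lambda$ over the functions with a given $\omega$ is harmonic on the punctured sphere, so the coefficients of its three logarithmic singularities add up to zero. In other words, the sum of the $d_i$ over all $f$ and all $i$ vanishes.

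We now sum over the ramification data, giving weights $\alpha$ to $o$, $\beta$ to $o'$ and $t$ to the other points. Near $b_i$ we absorb $\tau$ into $\sigma_i$ as in Proposition \ref{JM}. Either two points of degrees $m,m'$ are joined, or a point of degree $m+m'$ is split and the cover falls into two dessins. We drop the index $i$. Up to exchanging $o$ and $o'$, the cases with $d\ne0$ are the following, to be summed over ordered pairs $(m,m')$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
&weight&$d$\\\hline
split, $o$ and $o'$ in different dessins&$t_{m+m'}\,\partial_\alpha W_m\,\partial_\beta W_{m'}$&$\frac1m+\frac1{m'}$\\
split, $o$ is the split point&$\alpha_{m+m'}\,\partial_\beta W_m\,W_{m'}$&$\frac1m-\frac1{m+m'}$\\
join, $o$ is joined and $o'$ is not&$\alpha_m\,t_{m'}\,\partial_\beta W_{m+m'}$&$\frac1{m+m'}-\frac1m$\\
join, $o$ is joined to $o'$&$\alpha_m\,\beta_{m'}\,W_{m+m'}$&$-\frac1m-\frac1{m'}$
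\end{tabular}
\end{center}
The products of the last two columns are exactly the terms in the expansion of $\la U^\alpha_iU^\beta_i\,\theta H_i\ra$.
\end{proof}

\subsection{Two consequences}

\begin{cor}\label{second}
Let $(t,g)$ move along a smooth curve on which $\log g$ is affine, and denote derivatives along it by dots. Let $Y_i=\ddot\Phi_i\,\theta H_i+(\theta\dot\Phi_i)^2=\sum_mY^i_mx^m$, and let $Y_+$ be the direction $(Y^i_m)_{m\ge1}$. Then
\begin{equation}\label{Y}
Y_i(x)=\sum_{m\ge0}Y^i_mx^m+\partial_{Y_+}W_i(x).
\end{equation}
\end{cor}
\begin{proof}
The claim is equivalent to $\sum_i\la Y_iU^\beta_i\ra=0$ for all $\beta$. For constant directions, let
\[c(\alpha,\gamma;\beta)=\sum_i\big\la(\partial_\alpha\partial_\gamma\Phi_i\,\theta H_i+\theta U^\alpha_i\,\theta U^\gamma_i)\,U^\beta_i\big\ra.\]
Apply $\partial_\gamma$ to Proposition \ref{master}, use $\partial_\gamma H_i=-\theta U^\gamma_i$ and integrate by parts. This gives $c(\alpha,\gamma;\beta)=-c(\beta,\gamma;\alpha)$. As $c$ is symmetric in its first two arguments, it vanishes. This proves the claim when $g$ is constant, since the term coming from $\ddot t$ vanishes by Proposition \ref{master}. Finally, multiplying $g$ by $e^a$ amounts to multiplying each $t^1_j$ by $e^{ja}$ and rescaling $x$ in $\Phi_1$ by $e^{-a}$. A direct computation shows that such a rescaling does not change $Y_1$ when $a$ is affine.
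\end{proof}

By Euler's formula, replacing $(t,g)$ by $(e^at,e^{-a}g)$ multiplies $\Phi_i$ by $e^a$. Polarise Corollary \ref{second} between this scaling and a direction $\alpha$. The corresponding $Y_i$ is $U^\alpha_i\theta H_i-H_i\theta U^\alpha_i$, so that
\begin{equation}\label{mult}
\sum_i\la H_iU^\beta_i\,\theta U^\alpha_i\ra=0.
\end{equation}
We will also use the following restatement of the symmetry of the Hessian of $F$:
\begin{equation}\label{lagr}
\sum_i\la f_i\,\theta U^\beta_i\ra=0\text{ for all }\beta\iff f_i=U^\alpha_i+c_i\text{ for a direction }\alpha\text{ and constants }c_i.
\end{equation}
Let $\mathcal T$ be the space of the triples $U=(U^\alpha_i+c_i)_i$ with $c_1+c_2+c_3=0$. For such a triple, set
\[U_0(\eta)=\Big\la\frac{U_i\,\theta H_i}{\eta-H_i}\Big\ra,\qquad\text{so that}\qquad U_0'(\eta)=\Big\la\frac{\theta U_i}{\eta-H_i}\Big\ra=-\partial_\alpha\log G.\]
These are series in $1/\eta$, and the last equality, which comes from \eqref{spitzer}, shows that they do not depend on $i$.

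\begin{cor}\label{bilinear}
For $U\in\mathcal T$ and any direction $\beta$,
\begin{equation}\label{bil}
\sum_i\Big\la\frac{U_i\,\theta U^\beta_i}{\eta-H_i}\Big\ra=U_0\,(U^\beta_0)',\qquad
\sum_i\Big\la\frac{U_iU^\beta_i\,\theta H_i}{\eta-H_i}\Big\ra=U_0\,U^\beta_0.
\end{equation}
\end{cor}
\begin{proof}
Write $U_0=\sum_km_k\eta^{-k-1}$. We have $m_0=\la U_i\theta H_i\ra=\partial_\alpha DF$. Euler's formula $\sum t^i_jF^i_j=DF+2F$ shows that $\sum_i\la H_iU_i\ra=m_0$ as well. Since $\la H_i\theta U^\beta_i\ra$ does not depend on $i$, equations \eqref{mult} and \eqref{lagr} imply that $(H_iU_i)_i-(m_0,0,0)$ belongs to $\mathcal T$. The associated series is $\eta U_0-m_0$. By induction,
\[(H_i^kU_i)_i-\Big(\sum_{l<k}m_lH_1^{k-1-l},0,0\Big)\in\mathcal T\]
for all $k$. Pair this with $\theta U^\beta$, multiply by $\eta^{-k-1}$ and sum over $k$ to get the first identity. Symmetrising it and integrating in $\eta$ gives the second.
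\end{proof}

Two elements of $\mathcal T$ will be useful. They are $U^D_i=DF_i-\mathbf 1_{i=i_0}H_i$, whose direction is $\alpha^i_j=\mathbf 1_{i=i_0}\,jt^i_j$, and $U^E_i=\Phi_i+\mathbf 1_{i=i_0}H_i$, whose direction is $t-\alpha$.

\section{The critical point}

We return to our numerical weights, and take $g\le g_c$.

\subsection{The three random walks}

\begin{lemma}\label{finite}
At $g_c$, we have $D^2F<\infty$, and $H_{i_0}(x)<\infty$ for large $x$.
\end{lemma}
\begin{proof}
Proposition \ref{master}, with both factors equal to $U^D$, reads
\[\sum_{i,a,b}(a+b)\,t^i_{a+b}\,DF^i_a\,DF^i_b=\la H_{i_0}^2\,DW_{i_0}\ra.\]
The right-hand side is a finite sum. For $g<g_c$, \eqref{dom} thus gives $(D^2F)^2\lesssim D^2F\,(1+DF)$. Since $DF\le\eps D^2F+C_\eps$ for every $\eps>0$, the series $D^2F$ is bounded. The second claim follows from $F^{i_0}_a\le C^aDF$.
\end{proof}

By Cram\'er's theorem, the growth rate of $\la H_i^k\ra$ is $\inf_{x>0}H_i(x)$. This number therefore does not depend on $i$, and it is finite by Lemma \ref{finite}. We call it $\eta_c=\eta_c(g)$. By \eqref{spitzer} and Pringsheim's theorem, it is a singularity of $G$. Since $V_i$ diverges at its radius of convergence, the infimum is attained at a point $x^c_i$ smaller than this radius. For $\eta>\eta_c$, we let $x_i(\eta)>x_i^c$ be the solution of $H_i(x)=\eta$, and $y_i=\log x_i(\eta)$. All these quantities are continuous in $g\le g_c$, by convexity and monotone convergence. We write $\eta^*$ and $x^*_i$ for the values of $\eta_c$ and $x^c_i$ at $g_c$, and we set $s=\eta-\eta_c$.

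Fix $g_0\le g_c$. At $g_0$, the coefficients of $H_i(x^c_ix)/\eta_c$ are the step distribution of a walk with nonnegative mean. Its positive steps have exponential moments, and it can step by $-1$ because $W^i_1>0$. Its Wiener--Hopf factorisation \cite[Chapters XII and XVIII]{Fe} reads $\eta_c-H_i=\eta_c(1-L^+)(1-L^-)$, where $L^+$ and $L^-$ are series in $x$ and $1/x$ with nonnegative coefficients. If $z_i>x^c_i$ is close enough to $x^c_i$, the only zero of $1-L^+$ in $|x|\le z_i$ is a simple one at $x^c_i$. The factor $1-L^-$ has no zero in $|x|>x^c_i$. On the circle $|x|=z_i$ we thus have
\begin{equation}\label{WH}
\eta_c-H_i=xE^+E^-,\qquad E^-=(1-L^-)(1-x^c_i/x),
\end{equation}
where $E^+$ and $E^-$ are invertible absolutely convergent series in $x$ and in $1/x$.

We fix such \emph{outer radii} $z_i$ and keep $(\eta,g)$ close to $(\eta_c(g_0),g_0)$. Then $\eta-H_i$ has no zero on the outer circle, and has winding number $1$. For real $\eta>\eta_c$, the residue theorem gives
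\begin{equation}\label{res}
\Big\la\frac f{\eta-H_i}\Big\ra=\frac{f(x_i(\eta))}{\theta H_i(x_i(\eta))}+\Big\la\frac f{\eta-H_i}\Big\ra_{\rm out},
\end{equation}
where the last term is the mean over the outer circle. We also have, uniformly in $(\eta,g)$,
\begin{equation}\label{green}
\gamma^\eta_i(l):=\sum_k\eta^{-k-1}T_i^k(1,l)\asymp x_i(\eta)^{-l}.
\end{equation}
Indeed, $\eta\,x_i(\eta)^{l-1}\gamma^\eta_i(l)$ is the renewal sequence of the weak ascending ladder heights of the walk tilted by $x_i(\eta)$. These heights have uniform exponential tails, and are equal to $1$ with probability bounded below.

\subsection{Square root expansions}

Let $\|f\|$ be the sum of the absolute values of the terms of a triple of Laurent series on the outer circles, and let $\|\alpha\|=\sum|\alpha^i_j|z_i^j/j$. From now on, directions have finite norm. We call \emph{regular}, and denote by $\reg$, a function which is analytic in $\eta$ on a fixed disc around $\eta_c(g_0)$ and is continuous in $g$. For $U\in\mathcal T$ let
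\[\wh U(\eta)=\sum_iU_i(x_i(\eta))-U_0(\eta).\]
By \eqref{res}, $U_0=U_i(x_i(\eta))+r_i$ with $r_i$ regular, so that $\wh U=2U_0-\sum r_i$. By \eqref{res} and \eqref{bil}, the function $\sum_i(U_0-r_i)(U^\beta_0-r^\beta_i)-U_0U^\beta_0$ is regular. Expanding it, we obtain
\begin{equation}\label{hat}
U_i(x_i(\eta))=\tfrac12\wh U+\reg,\qquad \wh U\,\wh U^\beta=\reg.
\end{equation}
The regular terms are respectively $O(\|U\|)$ and $O(\|U\|\|U^\beta\|)$. These computations require that the series converge for $x^c_i<|x|\le z_i$, which the next lemma provides.

\begin{lemma}\label{bounded}
The series $U^\alpha_i$ converge for $x^c_i<|x|\le z_i$, and $\|U^\alpha\|\lesssim\|\alpha\|$.
\end{lemma}
\begin{proof}
Let first $g<g_c$, and let $\alpha\ge0$ have finite support. The domain of convergence of $W_2$ in $(x,g)$ is logarithmically convex, so $DW_2$ converges for $x>x^c_2$. By \eqref{dom}, so does $\partial_\alpha W_2$. The series $-(U^\alpha_0)'=\la\partial_\alpha H_i/(\eta-H_i)\ra$ has nonnegative terms and does not depend on $i$, so \eqref{green} gives the convergence for the other types.

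By \eqref{hat}, we have $\sum_i\partial_\alpha F_i(x_i(\eta))\lesssim\|U^\alpha\|$. Since $x_i(\eta)<z_i$, the terms of $\|U^\alpha\|$ with large negative index are absorbed by the left-hand side. So, for some fixed $J$,
\[\|U^\alpha\|+\sum_i\partial_\alpha F_i(x_i(\eta))\lesssim\|\alpha\|+\sum_i\sum_{l\le J}\partial_\alpha F^i_l.\]
For $\alpha=e^i_l$ with $l\le J$, the right-hand side is bounded by \eqref{dom} and Lemma \ref{finite}. Hence $a\,\partial^{i'}_aF^i_l\lesssim z_{i'}^a$, which gives $\partial_\alpha F^i_l\lesssim\|\alpha\|$ for general $\alpha$. Monotone convergence and linearity remove the restrictions on $g$ and $\alpha$.
\end{proof}

\begin{prop}\label{sqrt}
The function $\wh U^D/\sqrt s$ is regular and does not vanish. For every $\alpha$, the ratio $\varrho_\alpha=\wh U^\alpha/\wh U^D$ is regular and is $O(\|\alpha\|)$. There are regular functions $A$ and $M$ such that
\begin{equation}\label{G}
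G=A+\sqrt s\,M,\qquad y_i=-\log G+\reg.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{spitzer} and \eqref{res}, $-G'/G=y_i'+\reg$. The derivative of $\Phi_i(x_i(\eta))$ is $-\eta y_i'$, so \eqref{hat} gives
\begin{equation}\label{yprime}
y_i'=-(\wh U^E)'/(2\eta)+\reg.
\end{equation}
Take first $g=g_0$. As $G$ is singular at $\eta_c$, the analytic function $(\wh U^E)^2$ has a zero of odd order there. By \eqref{hat}, every $\wh U^\alpha$ is then $\sqrt s$ times an analytic function.

Choose $\alpha$ such that $\wh U^\alpha$ vanishes to the smallest possible order, and suppose that this order is at least $3/2$. Let $\beta$ have finite support. Applying \eqref{res} to the first identity of \eqref{bil} and to $(U^\beta_0)'$, we get
\[\sum_i\Big\la\frac{U^\alpha_i-U^\alpha_i(x_i(\eta))}{\eta-H_i}\,\theta U^\beta_i\Big\ra_{\rm out}=-\wh U^\alpha\,(U^\beta_0)'=O(s).\]
Let $\eta\downarrow\eta_c$. By \eqref{lagr}, the series $(U^\alpha_i-U^\alpha_i(x^c_i))/(\eta_c-H_i)$ on the outer circles are of the form $U^{\alpha'}_i+c_i$. Evaluating at $x_i(\eta)$ gives $\wh U^{\alpha'}=-\wh U^\alpha/s$, a contradiction. So the smallest order is $1/2$. By continuity in $\alpha$, it is attained by a basis direction. For this direction, \eqref{dom} gives $|\theta U^\alpha_2|\lesssim DW_2$ near $x^c_2$. The derivative of $DF_2(x_2(\eta))$ is therefore unbounded, and $\wh U^D$ has order $1/2$.

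For $g$ close to $g_0$, the function $(\wh U^D)^2$ thus has a single zero in a small disc, and this zero is simple. It is $\eta_c(g)$, since otherwise $\wh U^E$ and $G$ would be analytic at $\eta_c(g)$. The remaining claims follow from \eqref{hat} and by integrating \eqref{yprime}.
\end{proof}

We record three consequences. First, since $D\log G=-(U^D_0)'$,
\begin{equation}\label{DG}
DG=\reg+\frac{Q}{\sqrt s},\qquad Q\text{ regular and nonvanishing.}
\end{equation}
Second, differentiate $U^\alpha_i(x_i(\eta))=\frac12\varrho_\alpha\wh U^D+\reg$ and multiply by $\theta H_i=1/y_i'$, which is bounded. This gives
\begin{equation}\label{ratio}
\partial_\alpha W_i(x_i(\eta))=\varrho_\alpha(\eta)\,DW_i(x_i(\eta))+O(\|\alpha\|).
\end{equation}
Third, if $M(\eta_c)\ne0$ then $\sqrt s$ is an analytic function of $y_i$. In this case $\theta H_i(x^c_i)=0$ and, by Pringsheim's theorem, $W_i$ and $DW_i$ converge for some $x<x^c_i$. \emph{This case occurs for every $g<g_c$.} Indeed $A$, $M$ and $\eta_c$ are then analytic in $g$, and \eqref{G} and \eqref{DG} force $M(\eta_c)\,D\eta_c\ne0$.

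\subsection{Behaviour at $g_c$}

\begin{lemma}\label{crit}
At $g_c$, we have $M(\eta^*)=0$.
\end{lemma}
\begin{proof}
Suppose not. We can then choose $x'<x<x^*_2$ such that, at $g_c$, we have $DW_2(x')<\infty$ and $c:=-\theta H_2(x)>0$. Apply Corollary \ref{second} to the curve $\lambda\mapsto(t,ge^\lambda)$. All the $Y^i_m$ with $m\ge0$ have nonnegative coefficients. So, coefficientwise in $g$ and at the point $x$,
\[(-\theta W_2)\,D^2F_2\le\theta V_2\,D^2F_2+(DW_2)^2.\]
Letting $g\uparrow g_c$ shows that $D^2F_2(x)$ is finite at $g_c$.

Let $\mathcal A$ and $\mathcal B$ be the values at $g_c$ of $D^2F_2(x)$ and $DW_2(x)$ after multiplication of their $n$-th coefficients by $e^{\delta\min(n,N)}$. This factor is nondecreasing and submultiplicative, so $c\mathcal A\le\mathcal B^2$. Let $\mathcal B_0$ be the value of $\mathcal B$ at $\delta=0$. The terms of $\mathcal B$ in which the marked face has degree at most $\eps n$ sum to at most $\eps\mathcal A$. The others decay exponentially in $n$, because $x'<x$. So, for $\delta\le\delta_0(\eps)$ and all $N$,
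\[c\mathcal A\le(\eps\mathcal A+2\mathcal B_0)^2.\]
For small $\eps$ this excludes the value $\mathcal A=9\mathcal B_0^2/c$, while $\mathcal A\le\mathcal B_0^2/c$ at $\delta=0$. By continuity, $\mathcal A$ is bounded at $\delta_0$, uniformly in $N$. Hence $DF=\sum_jt^2_jW^2_j$ converges beyond $g_c$, which is absurd.
\end{proof}

At $g_c$ the functions $y_i'$ are therefore bounded, so that $\theta H_i(x^*_i)>0$ and
\begin{equation}\label{DW}
DW_i(x_i(\eta))\asymp s^{-1/2}.
\end{equation}
In particular $DW_2(x^c_2)\to\infty$ as $g\uparrow g_c$. Let $\rho^i_j$ be the value of $\varrho_{e^i_j}$ at $(\eta^*,g_c)$, and let $\rho_j=\rho^3_j$. These numbers are nonnegative by \eqref{ratio}. The direction $(jv_j)_j$ of type $3$ has the same function $\wh U$ as $U^D$. Thus
\begin{equation}\label{rho}
\sum_jjv_j\rho_j=1,\qquad j\rho_j\lesssim z_3^j.
\end{equation}
We will see that $jv_j\rho_j$ is the limiting law of the root degree.

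\begin{lemma}\label{heavy}
At $g_c$, we have $\sum_j\rho_j\,x_3(\eta)^{-j}\gtrsim s^{-1/2}$ as $s\downarrow0$.
\end{lemma}
\begin{proof}
By Proposition \ref{master} and \eqref{lagr}, for every $\alpha$ there is a direction $\bar\alpha$ such that $\theta U^{\bar\alpha}_i=U^\alpha_i\theta H_i-c_i$, with constant $c_i$. Then
\begin{equation}\label{bar}
\frac{d}{d\eta}U^{\bar\alpha}_i(x_i(\eta))=U^\alpha_i(x_i(\eta))-c_iy_i'.
\end{equation}
This is bounded, so $\varrho_{\bar\alpha}(\eta^*)=\sum\bar\alpha^i_m\rho^i_m$ is zero. For $\alpha=e^3_a$, we have
\begin{equation}\label{barexp}
\bar\alpha^i_m=\frac{\mathbf 1_{i=3}}a\,[x^{m-a}]\theta H_3-\sum_l(m+l)\,t^i_{m+l}\,\partial^i_lF^3_a.
\end{equation}
Multiply the relation $\sum\bar\alpha^i_m\rho^i_m=0$ by $ax^{-a}$, sum over $a$ and drop terms of known sign. For any $m$ with $\rho_m>0$, we get
\[\theta V_3(x)\sum_j\rho_jx^{-j}\ge\rho_m\sum_l(m+l)v_{m+l}\,\partial^3_lW_3(x)\gtrsim\sum_llv_l\,\partial^3_lW_3(x)=DW_3(x)+\theta W_3(x).\]
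Since $\theta W_3$ is bounded near $x^*_3$, we conclude by \eqref{DW}.
\end{proof}

\subsection{Concentration of the degrees}

Fix $a\ge1$, and let $N_a$ be the number of unmarked points of type $3$ and degree $a$. For $g<g_c$, let $\xi=N_a-\kappa|\m|$, where $\kappa=\kappa(g)\in[0,1]$ is chosen so that $W_2[\xi](x^c_2)=0$. By \eqref{ratio}, $\kappa(g)\to v_a\rho_a$ as $g\uparrow g_c$.

\begin{lemma}\label{var}
The series $DF[\xi^2]$ is bounded as $g\uparrow g_c$. The bound is uniform when $t^3_a$ is multiplied by $e^\lambda$ with $|\lambda|\le1$. Moreover $D^3F=\infty$ at $g_c$.
\end{lemma}
\begin{proof}
Apply Corollary \ref{second} to the curve which multiplies $t^3_a$ by $e^\lambda$ and $g$ by $e^{-\kappa\lambda}$. We have $\dot\Phi_i=F_i[\xi]$ and $\ddot\Phi_i=F_i[\xi^2]$, with an additional term $-v_ax^a/a$ in both when $i=3$. Hence
\[Y^i_m=\sum_l(m+l)\,t^i_{m+l}\,F^i_l[\xi^2]+\mathbf 1_{i=3}\,O(mv_m)\]
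for $m\ge1$, and also for $m=0$ if $i=2$. Evaluate \eqref{Y} for $i=2$ at $x^c_2$. Its left-hand side is zero, because $\theta H_2$ and $W_2[\xi]$ both vanish there. Since $\sum_mmv_m\partial^3_mW_2=DW_2$, the error terms contribute $O(DW_2)$. The other terms are nonnegative, and those with $i=3$ and $l=1$ add up to at least a constant times $F^3_1[\xi^2]\,DW_2$. So $F^3_1[\xi^2]\lesssim1$, and Lemma \ref{surgery}(ii) gives $DF[\xi^2]\lesssim1$. The constants come from \eqref{flex} and Lemmas \ref{surgery} and \ref{finite} only, whence the uniformity.

Using \eqref{flex} for the flexible types and Lemma \ref{surgery}(i) for the finite ones, we also get
\begin{equation}\label{Ynorm}
\|Y_+\|+Y^2_0\lesssim DF[\xi^2]+1.
\end{equation}
The same bound holds for the curve $(t,ge^\lambda)$, with $|\m|$ in place of $\xi$. For this curve, \eqref{Y} and \eqref{ratio} give $(DW_2)^2\lesssim D^3F\cdot DW_2$ at $x^c_2$. Hence $D^3F\to\infty$.
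\end{proof}

\begin{prop}\label{degrees}
For every $\eps>0$ there is $\delta>0$ such that, at $g_c$,
\[DF\big[e^{\delta|\m|}\,\mathbf 1_{\{|N_a-v_a\rho_a|\m||>\eps|\m|\}}\big]<\infty.\]
\end{prop}
\begin{proof}
Multiply $t^3_a$ by $e^\lambda$. The function $-\log g_c(\lambda)$ is convex, and by the exponential Markov inequality it is enough to show that it has derivative $v_a\rho_a$ at $0$. Let $\kappa_\lambda$ be a limit point of $\kappa(g)$ as $g\uparrow g_c(\lambda)$, so that $\kappa_0=v_a\rho_a$. By Lemma \ref{var} and Fatou's lemma, $DF[(N_a-\kappa_\lambda|\m|)^2]\le C$ at $g_c(\lambda)$, whereas $DF[|\m|^2]=\infty$. The dessins with $|N_a-\kappa_\lambda|\m||\le\eps|\m|$ thus already have radius of convergence $g_c(\lambda)$, for every $\eps$. It follows that $\kappa_\lambda$ is a subgradient of our convex function at $\lambda$.

Fix $g<g_c(0)$. For small $\lambda$, both $DF[(N_a-\kappa_\lambda|\m|)^2]$ and $DF[(N_a-\kappa_0|\m|)^2]$ are at most $2C$ at $(\lambda,g)$. So $\limsup_{\lambda\to0}(\kappa_\lambda-\kappa_0)^2\le8C/D^3F(g)$. Letting $g\uparrow g_c(0)$ shows that $\kappa_\lambda\to\kappa_0$, which gives the differentiability.
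\end{proof}

\subsection{The zero of $M$}

\begin{prop}\label{simple}
At $g_c$, we have $M'(\eta^*)>0$.
\end{prop}
\begin{proof}
As $G$ is convex, $M'(\eta^*)\ge0$. Suppose that $M'(\eta^*)=0$. At $g_c$, the singular part of $y_i$ is then $O(s^{5/2})$. So $y_2'$ and $y_2''$ are bounded, and $\theta^4F_2=-\theta^3W_2=O(s^{-1/2})$ at $x_2(\eta)$.

We first show that $\varrho'_\alpha(\eta^*)=0$ for $\alpha=e^3_a$. Return to the first curve in the proof of Lemma \ref{var}. By \eqref{Ynorm}, the direction $\beta=Y_+$ has bounded norm, and $\partial_\beta W_2(x^c_2)=O(1)$ by \eqref{Y}. So $\varrho_\beta(\eta_c)\to0$ as $g\uparrow g_c$, by \eqref{ratio}. At $x_2(\eta)$, for fixed $\eta>\eta^*$, equations \eqref{Y} and \eqref{ratio} now give
\[\theta H_2\cdot F_2[\xi^2]\le Y_2\lesssim1+(s+o(1))\,DW_2.\]
Let $g\uparrow g_c$. By \eqref{DW} and Fatou's lemma, $F_2[\xi^2](x^*_2)<\infty$ at $g_c$, where now $\xi=N_a-v_a\rho_a|\m|$. By the Cauchy--Schwarz inequality,
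\[|\theta^2F_2[\xi]|\le\big(F_2[\xi^2]\cdot\theta^4F_2\big)^{1/2}=O(s^{-1/4}).\]
The second derivative of $F_2[\xi](x_2(\eta))$ is thus $O(s^{-1/4})$. But this function is equal to $\frac12v_a(\varrho_\alpha-\rho_a)\wh U^D+\reg$, so $\varrho'_\alpha(\eta^*)=0$.

If there is a second flexible type, the same holds for it, by duality or by exchanging the colours. So the continuous linear form $\beta\mapsto\varrho'_\beta(\eta^*)$ only involves the finite types. We apply it to $\bar\alpha$, where $\alpha=e^3_a$. The singular part of $y_i'$ is $O(s^{3/2})$, so \eqref{bar} gives $\varrho'_{\bar\alpha}(\eta^*)=\frac23\rho_a$. By \eqref{barexp}, there is a fixed $J$ such that $\rho_a\lesssim\sum_i\sum_{l\le J}\partial^i_lF^3_a$ for all $a$. The series $\partial^i_lF_3$ converge at $x^*_3$, by \eqref{hat}. Hence $\sum_a\rho_a(x^*_3)^{-a}<\infty$, which contradicts Lemma \ref{heavy}.
\end{proof}

\begin{cor}\label{gap}
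Let $g=g_ce^{-\mu}$ with $\mu>0$ small. Then $M$ has a unique zero $\eta_0$ near $\eta^*$, which is real. The number $u=\eta_0-\eta_c$ tends to $0$ with $\mu$, and $u\gtrsim\sqrt\mu$.
\end{cor}
\begin{proof}
Only the lower bound needs a proof. Let $\Delta=sM^2$. By \eqref{DG}, $D\Delta=2MQ$. At $g_c$, the function $\Delta$ has a triple zero at $\eta^*$ and $2MQ$ has a simple one. So, at $g$, we have $|\Delta'(\eta^*)|\asymp\mu$ and $\Delta''(\eta^*)=O(\mu)$. On the other hand, $\Delta$ is $(\eta-\eta_c)(\eta-\eta_0)^2$ times a nonvanishing regular function. With $a=\eta^*-\eta_c\ge0$ and $b=\eta_0-\eta^*$, the two estimates give $\mu\lesssim a^2+b^2$ and $a-2b=O(a^2+b^2)$. Hence $u=a+b\gtrsim\sqrt\mu$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The main ingredient}

Join each sheet of a dessin or configuration $\m$ to its images under $\sigma_1$ and $\sigma_3$ by labelled arrows. This gives a graph of bounded degree. Let $\varphi$ be a function, with values in $[0,1]$, of the ball of some fixed radius around a sheet in this graph. Let $N(\m)$ be the sum of $\varphi$ over all the sheets.

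\begin{prop}\label{cosh}
For every small $\mu>0$ there is $\kappa\in[0,1]$ such that, at $g=g_ce^{-\mu}$,
\[DF\big[\cosh\big(\mu^{9/10}(N-\kappa|\m|)\big)\big]<\infty.\]
\end{prop}

\noindent\textbf{Proof that Theorem \ref{main} follows from Proposition \ref{cosh}.} By Lemma \ref{fekete} and Markov's inequality, a random rooted dessin with $n$ sheets satisfies $|N/n-\kappa|\le2\mu^{1/10}$ except with probability $e^{-\mu n+o(n)}$. Comparing two values of $\mu$ shows that $\kappa$ converges as $\mu\to0$. So $N/n$ is exponentially concentrated around a constant, for every $\varphi$. By compactness, these constants define the law of an infinite rooted graph.

By Proposition \ref{degrees} and \eqref{rho}, if $J$ is large then the proportion of sheets in points of type $3$ of degree larger than $J$ is at most $\eps$, except with exponentially small probability. The same holds for the other types, which are finite or can be exchanged with type $3$. The limit therefore has finite cycles and encodes an infinite map $M_\infty$. It also follows that, outside of a small proportion of the roots, the event $B_r(M_n,e)=b$ is determined by a ball of fixed radius in the graph of sheets. This gives the exponential bound. Finally, the root degree has law $jv_j\rho_j\lesssim v_jz_3^j$, and $z_3$ is smaller than the radius of convergence of $V_3$. Face degrees are bounded, or are treated by duality.\qed

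\medskip
In the rest of this section $g=g_ce^{-\mu}$, and the outer radii are those of $g_0=g_c$. We use four values of $\eta$. The first is $\eta_1=(\eta_c+\eta_0)/2$, which tends to $\eta^*$. The others, $\eta^*<\eta_2<\eta_3<\eta_4$, are close to $\eta^*$ and do not depend on $\mu$. We fix $\eta_3$ and $\eta_4$, with $x_i(\eta_4)<z_i$. We then choose $s_2=\eta_2-\eta^*$ small, and finally take $\mu$ small. The constants $c_0,C_0$ do not depend on $s_2$, while implicit constants may.

\subsection{A quadratic equation}

Let $\|f\|_{\eta'}=\sum_\ell|f(\ell)|\prod_ix_i(\eta')^{-\ell_i}$, and take $\eta_c<\eta<\eta'$. Summing \eqref{lin} for $i=1$ against $\gamma^{\eta'}_1$ gives
\[P(1,\ell_2,\ell_3)=\sum_{\ell_1}\gamma_1^{\eta'}(\ell_1)\big(P_0+(\eta'-\eta)P\big)(\ell).\]
Doing the same for $i=2$ and $i=3$, we obtain
\begin{equation}\label{chain}
G(\eta)\ge(\eta'-\eta)^2\sum_\ell\prod_i\gamma^{\eta'}_i(\ell_i)\,\big(P_0+(\eta'-\eta)P\big)(\ell).
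\end{equation}
This holds coefficientwise in $g$, so we may apply $D$ to it. With \eqref{green}, \eqref{G} and \eqref{DG}, it shows that $P_0$ and $P(\eta_1)$ are bounded in $\|\cdot\|_{\eta_2}$, and that
\begin{equation}\label{firstmom}
\|DP(\eta_1)\|_{\eta_2}\lesssim u^{-1/2},\qquad\|DP(\eta_2)\|_{\eta_3}\lesssim1.
\end{equation}

Identify a sequence $f$ with $\sum_{l\ge1}f(l)x^{-l}$. Then $(\eta-T_i)f$ is the part of $(\eta-H_i)f$ with negative exponents. By \eqref{WH}, at $(\eta^*,g_c)$ this operator is onto on $\ell^1(z_i^{-l})$. Its kernel is spanned by $1/(xE^-)$, which has positive coefficients. So $f\mapsto((\eta-T_i)f,f(1))$ is an isomorphism, and this remains true nearby.

Consider the data $d=(W_1,W_2,W_3,P_0)$, with the $\ell^1$ norm $\|d\|$ given by the outer radii. By the above, we can solve \eqref{lin} for $i=3,2,1$ in turn, and express $P$ as an affine function of $G$. Hence
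\[S=a(\eta,d)\,G+b(\eta,d),\]
where $a$ and $b$ are analytic in $(\eta,d)$ near the critical values, and $a>0$ there. Equation \eqref{dyson} becomes
\[aG^2+(b-\eta)G+1=0.\]
Substituting \eqref{G} gives $\eta-b=2aA$. So the function $K=\eta-b-2aG$ is equal to $-2a\sqrt s\,M$. By Proposition \ref{simple} and Corollary \ref{gap}, it changes sign between $\eta_1$ and $\eta_2$:
\begin{equation}\label{K}
K(\eta_1)\ge c_0u^{3/2},\qquad K(\eta_2)\le-c_0s_2^{3/2}.
\end{equation}

\subsection{Inserting the pattern}

Choose $\kappa\in[0,1]$ such that $G[N-\kappa|\m|]=0$ at $\eta_1$. For $0\le\lambda\le\mu^{9/10}$ and an integer $L\ge1$, let
\[X=\lambda(N-\kappa|\m|),\qquad\psi(X)=\sum_{k=1}^L\frac{X^{2k}}{(2k)!}.\]
All the estimates below are uniform in $L$. Let $\chi(X)=\psi'(X)-X$. We have $|\chi|\lesssim\psi$, and the binomial formula gives, for $|\delta|\le1$,
\begin{equation}\label{psi}
\begin{aligned}
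\psi(X+X')&=\psi(X)+\psi(X')+XX'+X\chi(X')+X'\chi(X)+O\big(\psi(X)\psi(X')\big),\\
\psi(X+\delta)&=\psi(X)+O\big(|\delta|(|\delta|+|X|+\psi(X))\big).
\end{aligned}
\end{equation}
We write $\wt R=R[\psi(X)]$ for any generating function $R$, and set
\[\Xi=\|\wt P(\eta_1)\|_{\eta_2},\qquad\zeta=\sum_i\wt W_i(x_i(\eta_2)),\qquad
\Err=\lambda^2u^{-1/2}+\lambda u^{-1/2}\zeta+\lambda\Xi+\Xi(\Xi+\zeta).\]
The underlying series converge for a slightly larger $g$. So $\Xi$ and $\zeta$ are finite, and they are polynomials in $\lambda$ which vanish at $0$. Let $\wt T_if(l)=\sum_{j<l}\wt W^i_jf(l-j)$.

\begin{lemma}\label{tilt}
For $\eta_1\le\eta\le\eta_3$, on the same sets as in \eqref{lin} and in the norm $\|\cdot\|_{\eta_2}$,
\begin{equation}\label{lintilt}
(\eta-T_i)\wt P=\wt P_0+\wt T_iP+O(\Err).
\end{equation}
For $\eta\in\{\eta_1,\eta_2\}$, we have $\eta\wt G=\wt GS+G\wt S+O(\Err)$.
\end{lemma}
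\begin{proof}
Absorbing a transposition changes one of the $\sigma_i$ at two sheets. So, in the bijection which proves \eqref{lin}, $X$ is the sum of its values on the resulting pieces, up to $O(\lambda)$. We expand by \eqref{psi} and bound all the other terms in absolute value. For the piece containing $p$, the norms of $P$, $P[|X|]$ and $\wt P$ are $O(1)$, $O(\lambda u^{-1/2})$ and at most $\Xi$, by \eqref{firstmom}. For the other piece, the values of $W_i$, $W_i[|X|]$ and $\wt W_i$ at $x_i(\eta_2)$ are $O(1)$, $O(\lambda)$ and at most $\zeta$. This gives \eqref{lintilt}.

In the bijection which proves \eqref{dyson}, $X$ is exactly additive. By \eqref{psi}, it is enough to show that $G[X]$ and $S[X]$ are $O(\lambda)$. At $\eta_2$, this follows from \eqref{firstmom}. At $\eta_1$, we have $G[X]=0$ by the choice of $\kappa$. The identity $\eta G[X]=G[X]\,S+G\,S[X]+O(\lambda)$ then gives $S[X]=O(\lambda)$.
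\end{proof}

Thus, up to $O(\Err)$, the pair $(\wt P,\wt d)$ solves the linearisation of \eqref{lin} and \eqref{dyson} at $(P,d)$. Eliminating $\wt P$ as in the previous subsection, we obtain
\[K(\eta)\,\wt G(\eta)=r_\eta(\wt d)+O(\Err),\qquad\eta\in\{\eta_1,\eta_2\},\]
where $r_\eta$ is the linear form $G\,(G\,\partial_da+\partial_db)$. By \eqref{G} and Lemma \ref{crit}, we have $\|r_{\eta_1}-r_{\eta_2}\|\le C_0s_2$ for small $\mu$. We subtract the two equations and use \eqref{K}:
\begin{equation}\label{key}
u^{3/2}\,\wt G(\eta_1)+s_2^{3/2}\,\wt G(\eta_2)\le C_0s_2\|\wt d\|+O(\Err).
\end{equation}
The next lemma absorbs the first term on the right. This is where the concentration of the degrees is used.

\begin{lemma}\label{absorb}
We have $\Xi\lesssim\wt G(\eta_1)+\Err$ and $\zeta\lesssim\wt G(\eta_2)+\Err$. For every $\eps>0$, if $s_2$ is small enough, then
\[\|\wt d\|\le\eps s_2^{1/2}\,\wt G(\eta_2)+O(\Err).\]
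\end{lemma}
\begin{proof}
Since $\wt T_iP\ge0$, equation \eqref{lintilt} shows that \eqref{chain} holds for $\wt G,\wt P_0,\wt P$, up to $O(\Err)$, whenever $\eta'\ge\eta_2$. The choice $(\eta,\eta')=(\eta_1,\eta_2)$ gives the first claim. The choice $(\eta_3,\eta_4)$ bounds the norm of $\wt P_0$ by $C_0\wt G(\eta_3)+O(\Err)$.

Next, restrict \eqref{lintilt} to the $i$-th axis and sum it against $\gamma^\eta_i$, for $\eta\in\{\eta_2,\eta_3\}$. This gives $\wt G(\eta)=\sum_l\gamma^\eta_i(l)\,\wt T_iP(l)+O(\Err)$. By \eqref{green},
\begin{equation}\label{axis}
\wt G(\eta)\ge c_0\wt W_i(x_i(\eta))-O(\Err),\qquad\wt G(\eta_3)\le C_0\wt W_3(x_3(\eta_3))+O(\Err).
\end{equation}
This proves the second claim, and also $\|\wt d\|\le C_0\wt W_3(x_3(\eta_3))+O(\Err)$.

It remains to compare the values of $\wt W_3$ at $x_3(\eta_3)$ and $x_3(\eta_2)$. Let $\wt Z=DF[\psi(X)]$. We have $\wt W^3_j=(j/v_j)F[N_j\psi(X)]$ and $\psi(X)\le\cosh(\lambda|\m|)-1$. So, for fixed $j$ and $\eps'>0$ and for small $\mu$, Proposition \ref{degrees} gives
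\[|\wt W^3_j-j\rho_j\wt Z|\le\eps'\wt Z+O(\lambda^2).\]
Let $w(\eta)=\sum_jj\rho_jx_3(\eta)^{-j}$, computed at $g_c$. It is finite for $\eta>\eta^*$ by \eqref{rho}, since $z_3$ can be taken arbitrarily close to $x_3^*$ there. We use the last estimate for $j\le J$, with $J$ large, and the inequality $x_3(\eta_2)<x_3(\eta_3)$ for $j>J$. For every $\eps''>0$ this yields
\begin{align*}
\wt W_3(x_3(\eta_2))&\ge\tfrac12w(\eta_2)\wt Z-O(\lambda^2),\\
\wt W_3(x_3(\eta_3))&\le2w(\eta_3)\wt Z+\eps''\,\wt W_3(x_3(\eta_2))+O(\lambda^2).
\end{align*}
By Lemma \ref{heavy}, and because of the additional factor $j$ in $w$, we have $s_2^{1/2}w(\eta_2)\to\infty$ as $s_2\to0$. Together with \eqref{axis}, this proves the last claim.
\end{proof}

\subsection{End of the proof}

We fix $s_2$ small enough for Lemma \ref{absorb} to turn \eqref{key} into
\[u^{3/2}\,\Xi+\zeta\lesssim\lambda^2u^{-1/2}+\lambda u^{-1/2}\zeta+\lambda\Xi+\Xi(\Xi+\zeta).\]
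By Corollary \ref{gap}, $\lambda\le\mu^{9/10}\lesssim u^{9/5}$. For small $\mu$, the second and third terms on the right are therefore absorbed by the left-hand side. So is the last one, provided that $\Xi\le cu^{3/2}$ for a small constant $c$. Under this condition we get
\[\Xi\lesssim\lambda^2u^{-2}\lesssim u^{8/5},\qquad\zeta\lesssim1.\]
For small $\mu$, the first bound is less than $\frac c2u^{3/2}$. Since $\Xi$ is continuous in $\lambda$ and vanishes at $0$, the condition holds for all $\lambda\le\mu^{9/10}$. Hence $DF[\psi(X)]=\sum_jv_j\wt W^3_j\lesssim\zeta\lesssim1$, uniformly in $L$. Letting $L\to\infty$ proves Proposition \ref{cosh}.\qed

\section{One-endedness and recurrence of the infinite map}

\begin{theo}
Under \emph{(A)}, the map $M_\infty$ is almost surely one-ended and recurrent.
\end{theo}
\begin{proof}
Suppose that $M_\infty$ has several ends with positive probability. Its faces are finite, so it then contains a simple cycle with infinitely many edges on each side. As the root of $M_n$ is uniform, there is $l$ such that, with positive probability, the root of $M_\infty$ lies on such a cycle of length at most $l$.

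Let $\mathcal C_k$ be the event that the root lies on a simple cycle of length at most $l$ with at least $k$ edges on each side. This is a local event. Cut along the cycle and fill the two new faces. By \eqref{flex}, the total weight of the rooted dessins with $n$ sheets in $\mathcal C_k$ is at most a constant times $\sum Z_{n'}Z_{n''}$. The sum is over $n',n''\ge k$ with $n'+n''=n+O(1)$, and the constants do not depend on $k$. Multiplying by $n^2g^n$ and summing over $n$ gives
\[D^3F[\mathbf 1_{\mathcal C_k}]\lesssim D^3F\cdot\sum_{n\ge k}Z_ng_c^n.\]
Divide by $D^3F$, which tends to infinity as $g\uparrow g_c$ by Lemma \ref{var}. By Theorem \ref{main}, we get $\pr(M_\infty\in\mathcal C_k)\lesssim\sum_{n\ge k}Z_ng_c^n$. This tends to $0$ by Lemma \ref{finite}, a contradiction.

For recurrence we argue as in \cite{St}. Gurel-Gurevich and Nachmias \cite[Theorem 1.1]{GGN} proved that a distributional limit of finite planar graphs, rooted according to the stationary measure, is almost surely recurrent if its root degree has an exponential tail. Theorem \ref{main} provides these hypotheses. Loops and multiple edges can be removed beforehand by subdividing every edge twice, which affects neither the hypotheses nor the conclusion.
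\end{proof}

\end{document}
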